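\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\oQ}{\overline{\mathbb{Q}}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\oU}{\overline{U}}
\newcommand{\oV}{\overline{V}}
\newcommand{\Vf}{V^{\mathrm{free}}}
\newcommand{\hh}{\hat h}
\DeclareMathOperator{\ord}{ord}
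\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Small points and Vojta's conjecture]{Small points on abelian varieties,\\ fibered powers, and Vojta's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming Vojta's conjecture over $\QQ$, we prove that the rational points of an abelian variety $A/K$ whose canonical height is at most $C$ times the height of $A$ lie in boundedly many cosets of an abelian subvariety of much smaller height. The constant $C$ is arbitrary. The bound depends only on $C$, $\dim A$ and $[K:\QQ]$, and not on the Mordell--Weil rank. The Lang--Silverman conjecture follows for all abelian varieties, uniformly in the degree of the field. We also bound the number of integral points on minimal Weierstrass equations over $\QQ$ by an absolute constant, and obtain an analogue for K3 surfaces. The geometric input is an unconditional positivity theorem for high fibered powers of families with trivial canonical bundle.
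\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main result: arithmetic}

In 1978 Lang conjectured that a rational point of infinite order on an elliptic curve has canonical height at least a constant times the height of the curve \cite[p.~92]{Lang}. Silverman extended the conjecture to abelian varieties \cite{Sil84}. Our main result is conditional on Vojta's conjecture (Conjecture~\ref{conj:Vojta} below) and goes beyond these predictions. It treats the points whose height is at most \emph{any} given multiple of the height of the variety, and it bounds them without reference to the rank.

For an abelian variety $A\neq0$ over a number field $K$, put
\[
H(A)=\max\{1,h_F(A)\}+\log N(A).
\]
Here $h_F$ is the stable Faltings height, and $N(A)$ is the product of the rational primes lying below a place of bad reduction of $A/K$. We put $H(0)=0$. For a polarization $\lambda$, let $L_\lambda$ be the pullback of the Poincar\'e bundle by $(\mathrm{id},\lambda)$, and let $\hh_\lambda=\frac12\hh_{L_\lambda}$. If $\lambda$ comes from a symmetric ample line bundle $L$, then $\hh_\lambda$ is the absolute N\'eron--Tate height $\hh_L$. Set
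\[
\Sigma_C(A,\lambda)=\{P\in A(K):\ \hh_\lambda(P)\le C\,H(A)\}.
\]

\begin{theorem}[Uniform bound for small points]\label{Th:main}
Assume Vojta's conjecture. Fix integers $g,d\geq1$ and a real number $C\ge2$. There is an integer $c$ with the following property. For every polarized abelian variety $(A,\lambda)$ of dimension $g$ over a number field $K$ of degree at most $d$, the set $\Sigma_C(A,\lambda)$ is contained in at most $c$ cosets of an abelian subvariety $B\subset A$, defined over $K$, with
\[
H(B)\le H(A)/C.
\]
In particular, $\#\Sigma_C(A,\lambda)\le c$ if $A$ is simple over $K$.
\end{theorem}

\begin{corollary}[Lang--Silverman bound]\label{Cor:LS}
Assume Vojta's conjecture. There is $\kappa=\kappa(g,d)>0$ such that, for $(A,\lambda)$ and $K$ as above,
\[
\hh_\lambda(P)\ge\kappa\,H(A)\qquad\text{for all $P\in A(K)$ with $\ZZ P$ Zariski dense in $A$.}
\]
Moreover, $\#A(K)_{\mathrm{tors}}$ is bounded in terms of $g$ and $d$.
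\end{corollary}

There is no restriction on the reduction of $A$ or on the degree of $\lambda$. One may replace $H(A)$ by the Faltings height of the N\'eron model over $K$; see Remark~\ref{Rem:unstable}.

\begin{remark}
The subvariety $B$ cannot be omitted: consider $E\times E_0$, where $E_0$ is fixed and of positive rank and $H(E)\to\infty$. The constant $c$ must depend on $C$, because of the multiples of a single point. For simple $A$, the theorem says that the $j$-th successive minimum of the Mordell--Weil lattice, divided by $H(A)$, tends to infinity with $j$, uniformly in $A$. It does not bound the rank itself.
\end{remark}

\subsection{Main results: geometry}

The geometry behind Theorem~\ref{Th:main} is unconditional, and it is not special to abelian varieties.

\begin{definition}\label{Def:family}
Let $G$ be a finite group. A \emph{Calabi--Yau $G$-family} over $\QQ$ or $\CC$ is a smooth projective $G$-equivariant morphism $f\colon\cX\to M$ of reduced quasi-projective schemes, with geometrically connected fibers of a fixed positive dimension, such that for every geometric point $s$ of $M$:
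\begin{enumerate}
\item[(a)] the canonical bundle of $\cX_s$ is trivial;
\item[(b)] the Kodaira--Spencer map $T_sM\to H^1(\cX_s,T_{\cX_s})$ is injective;
\item[(c)] every $\sigma\in G\smallsetminus\{1\}$ that fixes $s$ acts nontrivially on $\cX_s$.
\end{enumerate}
\end{definition}

The universal abelian variety and the universal polarized K3 surface, both with level-$3$ structure, are examples. The conditions are inherited by the restriction to any reduced, locally closed, $G$-stable subscheme of $M$. We allow all our schemes to be disconnected.

\begin{theorem}[Eventual positivity]\label{Th:positivity}
Let $\cX\to U$ be a Calabi--Yau $G$-family over $\CC$ with $U$ smooth, and let $\psi\colon U\to\PP^N$ be a $G$-invariant morphism. The following holds for all sufficiently large and divisible $n$.

Let $V=\cX\times_U\dots\times_U\cX$ be the $n$-th fibered power, and let $\Vf\subset V$ be the open set on which the diagonal action of $G$ is free. Let $Y$ be a smooth projective compactification of $\Vf/G$ whose boundary is a reduced divisor $E$, and on which $\psi$ induces a morphism $\psi_Y\colon Y\to\PP^N$. Then some positive multiple of
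\[
K_Y-E-\psi_Y^*\cO(1)
\]
has a section that does not vanish identically on any component of $Y$.
\end{theorem}

\subsection{Discussion: geometry}

\subsubsection*{Fibered powers}
Abramovich and V\'arilly-Alvarado \cite{AV} make a subvariety of $\mathcal A_g$ into one of general type by raising the level. We keep the level fixed and pass to a fibered power, a device of Caporaso, Harris and Mazur \cite{CHM}, developed further in \cite{AbrFibered}. Our fibers have Kodaira dimension zero, so $Y$ is not of general type, and Lang's conjecture on rational points says nothing about it. However, each factor adds a copy of the Hodge bundle to the canonical class, and Vojta's conjecture detects this.

When $U$ is the whole Siegel variety, the Kodaira dimensions of these powers were studied by Ma \cite{Ma}. Ih \cite{Ih} and Ascher and Javanpeykar \cite{AJ} applied Vojta's conjecture to families of varieties of general type, and obtained upper bounds for heights of points. Our bounds go the other way. Looper \cite{Looper} applied a higher-dimensional form of the conjecture to tuples of preperiodic points of a polynomial.

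\subsubsection*{The boundary}
The twists of an abelian variety all have the same moduli point, so the Hodge bundle cannot see their heights. The divisor $E$ does see them, because a rational point of $Y$ meets $E$ at the primes where the twist ramifies. In a high power the fixed loci of $G$ have large codimension. As in the Reid--Tai criterion \cite{Tai}, this forces pluricanonical forms to vanish along the divisors lying above them.

\subsection{Discussion: arithmetic}

\subsubsection*{Context: elliptic curves}
Torsion on elliptic curves over fields of bounded degree is bounded by Merel's theorem \cite{Merel}. Hindry and Silverman \cite{HS} deduced Lang's height conjecture from Szpiro's conjecture. By a covering argument, such a lower bound controls $\#\Sigma_C$ by a quantity exponential in the rank.

The rank-free bound is a stronger kind of statement, and it fails in a setting where Szpiro's inequality holds. Over $\overline{\mathbb F}_p(u)$, with $p$ odd and $r=p^f+1$, the curve $y^2=x(x+1)(x+u^r)$ has height $r/2$. Ulmer \cite{Ulmer} found $r$ points on it of canonical height less than $r/2$, generating a group of rank $r-2$.

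\subsubsection*{Context: higher dimension}
Under Lang's conjecture, \cite{AV} bounds full level-$p^r$ structures for fixed $p$. Under Vojta's conjecture, \cite{AVVojta} bounds all full level structures. Looper and Yap \cite{LY} recently proved the torsion and Lang--Silverman conjectures over function fields of characteristic zero.

The closest work over number fields is that of Gao and Gu \cite{GG}. They prove both conjectures for \emph{semistable} abelian varieties over a fixed number field, assuming a generalization of Szpiro's conjecture. They note that uniformity in the degree would follow by Weil restriction if semistability could be removed. Corollary~\ref{Cor:LS} removes it, at the price of assuming Vojta's conjecture in place of theirs. We know of no earlier result, conditional or not, that bounds $\Sigma_C$ for all $C$ independently of the rank.

\subsubsection*{Vojta's conjecture}
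We use only the case of rational points over $\QQ$ of \cite[Conjecture~3.4.3]{Vojta}.

\begin{conjecture}[Vojta]\label{conj:Vojta}
Let $Y$ be a smooth projective variety over $\QQ$, let $D$ be a simple normal crossings divisor on $Y$, and let $h_Y$ be a height attached to an ample divisor. Let $S$ be a finite set of places and $\epsilon>0$. There is a proper closed subset $Z\subset Y$ such that
\[
m_S(D,z)+h_{K_Y}(z)\le\epsilon\,h_Y(z)+O(1)\qquad\text{for all }z\in(Y\smallsetminus Z)(\QQ).
\]
\end{conjecture}

Here $m_S(D,z)$ is the sum over $S$ of the local heights of $D$. Theorem~\ref{Th:main} and Corollary~\ref{Cor:LS} need only the case $D=0$.

Alp\"oge announced proofs of Vojta's conjecture and of several other Diophantine conjectures on December 7, 2026; see \cite[\S1.4]{Turcas}, and also \cite{OpenAI}. We have not seen these proofs, nor the full list of announced statements, and we keep the conjecture as a hypothesis. Any proof of it makes all the results of this paper unconditional.

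\subsubsection*{From eventual positivity to the uniform bound}
On a quasi-projective $\QQ$-scheme we write $h$ for $1$ plus the Weil height attached to a chosen projective immersion.

Fix a Calabi--Yau $G$-family $f\colon\cX\to M$ over $\QQ$ and an $f$-ample line bundle $\cL$. A rational point of the stack $[M/G]$ is represented by a pair $\xi=(s,\rho)$. Here $s\in M(\oQ)$, and $\rho\colon\mathrm{Gal}(\oQ/\QQ)\to G$ is a continuous homomorphism with $\tau s=\rho(\tau)^{-1}s$ for all $\tau$. The rational points of the corresponding twist of $\cX_s$, and the height of $\xi$, are
\[
\cX_\xi(\QQ)=\{P\in\cX_s(\oQ):\ \tau P=\rho(\tau)^{-1}P\text{ for all }\tau\},\qquad
H(\xi)=h(s)+\!\!\sum_{\rho\text{ ramified at }p}\!\!\log p.
\]
This height is in the spirit of the heights on stacks of \cite{ESZB}.

Fix also a finite set $S$ of places and a $G$-invariant morphism $t\colon\cX\to\PP^1$ that is not identically $\infty$ on any fiber. For $P\in\cX_\xi(\QQ)$ we have $t(P)\in\PP^1(\QQ)$, and we put
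\[
m(P)=\sum_{v\in S}\log^+|t(P)|_v\in[0,\infty].
\]
The choice $t=0$, for which $m=0$, is allowed.

\begin{theorem}[Fiberwise inequality]\label{Th:fiberwise}
Assume Vojta's conjecture. For every $\epsilon>0$ there are constants $\delta$ and $c$ with the following property. For every $\xi=(s,\rho)$ there is a nonzero section of $\cL^{\delta}$ on $\cX_s$ such that all $P\in\cX_\xi(\QQ)$ outside its zero locus satisfy
\begin{equation}\label{eq:fiberwise}
H(\xi)+m(P)\le\epsilon\,h(P)+c.
\end{equation}
If $t=0$, only the case $D=0$ of the conjecture is needed.
\end{theorem}

\begin{corollary}\label{Cor:divisor}
Assume Vojta's conjecture. For every $C>0$ there is $\delta$ such that, for every $\xi=(s,\rho)$, some nonzero section of $\cL^\delta$ on $\cX_s$ vanishes at all $P\in\cX_\xi(\QQ)$ with $h(P)\le C\,H(\xi)$.
\end{corollary}

On an abelian variety, sums of small points are small. A zero estimate therefore turns the divisor of Corollary~\ref{Cor:divisor} into finitely many cosets, and Theorem~\ref{Th:main} follows by induction.

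\subsubsection*{Further variants}
Abramovich \cite{AbrIntegral} showed that the Lang--Vojta conjecture bounds the number of integral points on semistable elliptic curves over $\QQ$. His method does not cover minimal models with additive reduction. Call an equation $y^2=x^3+ax+b$ with $a,b\in\ZZ$ and $4a^3+27b^2\neq0$ \emph{quasi-minimal} if no prime $p$ satisfies both $p^4\mid a$ and $p^6\mid b$.

\begin{theorem}[Uniform bound for integral points]\label{Th:integral}
Assume Vojta's conjecture, and let $S$ be a finite set of places containing $\infty$. The number of $S$-integral solutions of a quasi-minimal equation is bounded in terms of $S$ alone.
\end{theorem}

In particular, the number of representations of a cube-free integer as a sum of two cubes is then bounded. For K3 surfaces, with heights defined by the universal family (see \S\ref{Sec:K3}), we obtain the following.

\begin{theorem}[Small points on K3 surfaces]\label{Th:K3}
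Assume Vojta's conjecture. Fix an integer $e\ge1$ and $C>0$. On every polarized K3 surface $X/\QQ$ of degree $2e$, the rational points with $h(P)\le C\,H(X)$ lie on a curve whose degree is bounded in terms of $e$ and $C$.
\end{theorem}

\section{Proof of the uniform bound and its variants}

In this section we take Theorem~\ref{Th:fiberwise} for granted. The notation $F\ll F'$ means $F\le cF'$, with $c$ depending only on data that have been fixed. The lemmas are unconditional.

\subsection{Preliminaries}

We use two elementary facts about heights on quasi-projective $\QQ$-schemes.
\begin{enumerate}
\item[(H1)] If $u\colon X\to X'$ is a morphism, then $h\circ u\ll h$. If $u$ is finite, then also $h\ll h\circ u$.
\item[(H2)] Fix a model over $\ZZ$ of the projective closure of $X$ and of its boundary. For $x\in X(\oQ)$ of bounded degree, the sum of $\log p$ over the primes $p$ above which $x$ meets the boundary is $\ll h(x)$.
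\end{enumerate}
For (H1), work on finitely many affine open sets. There the coordinates of $u$ are polynomials, and in the finite case the coordinates of $X$ satisfy monic equations over $X'$. For (H2), one of finitely many forms defining the boundary is nonzero at $x$; apply the product formula to its value.

We also use the following results on abelian varieties.
\begin{enumerate}
\item[(A1)] The height $h_F$ is additive in products, invariant under duality, and bounded below in terms of the dimension. It changes by at most $\frac12\log\deg\phi$ under an isogeny $\phi$. On the coarse moduli space $\mathcal A_g$ one has $\max\{1,h_F\}\ll h$. See \cite{Faltings,Raynaud} and \cite[V.4]{FC}.
\item[(A2)] Let $A$ and $A'$ be isogenous abelian varieties of dimension $g$ over a field $K$ of degree at most $d$. There is a $K$-isogeny $A\to A'$ of degree at most $c(g,d)\max\{1,h_F(A)\}^{c(g)}$ \cite[Th\'eor\`eme~1.4]{GR}.
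\item[(A3)] On an abelian scheme $f\colon\cX\to M$ over a smooth quasi-projective base, with a polarization $\lambda$, one has $h(P)\ll\hh_\lambda(P)+h(f(P))$. This is part of the Silverman--Tate theorem; see \cite[Theorem~A]{Sil83} and \cite[Theorem~A.1]{DGH}.
\item[(A4)] (Zarhin's trick.) Let $(A,\lambda)$ be polarized over $K$. Then $Z=(A^\vee)^4\times A^4$ has a principal polarization $\mu$ over $K$, and there is a $K$-isogeny $u\colon A^4\times A^4\to Z$ such that $u(0,y)=(0,y)$ and $u^*\mu$ is the product polarization $\lambda^{\times8}$ \cite[Remark~16.12]{Milne}.
\end{enumerate}
In (A4) the isogeny is $u(x,y)=(\lambda x,\,y-\alpha x)$, where $\alpha$ is the $4\times4$ matrix of an integral quaternion whose norm is $-1$ modulo $\deg\lambda$.

\begin{lemma}\label{Lem:tensor}
Let $L$ be a line bundle on a projective variety $X$ over $\oQ$, and let $\Sigma\subset X(\oQ)$. If a nonzero section of $L^{\boxtimes n}$ vanishes on $\Sigma^n$, then a nonzero section of $L$ vanishes on $\Sigma$.
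\end{lemma}

\begin{proof}
Otherwise evaluation at finitely many points of $\Sigma$ is injective on $H^0(X,L)$. Its $n$-th tensor power is then injective on $H^0(X,L)^{\otimes n}=H^0(X^n,L^{\boxtimes n})$.
\end{proof}

\begin{lemma}\label{Lem:quotient}
Let $R$ be an abelian variety over $\QQ$, and let $B$ be a quotient of $R_K$ over a number field $K$. Then $H(B)\ll H(R)$, with a constant depending only on $\dim R$ and $[K:\QQ]$.
\end{lemma}

\begin{proof}
The variety $R_K$ is isogenous to $B\times B'$ for some $B'$ over $K$. By (A1) and (A2),
\[
h_F(B)+h_F(B')\le h_F(R)+O\bigl(1+\log\max\{1,h_F(R)\}\bigr),
\]
and $h_F(B')$ is bounded below. Good reduction passes to quotients, so $N(B)$ divides $N(R)$.
\end{proof}

\subsection{Proof of Corollary~\ref{Cor:divisor}}

Apply Theorem~\ref{Th:fiberwise} with $t=0$ and $\epsilon=1/(2C)$. Suppose that $h(P)\le CH(\xi)$ and that $P$ satisfies \eqref{eq:fiberwise}. Then $H(\xi)\le2c$, so $h(P)\le2Cc$. The point $P$ has degree at most $|G|$. By Northcott's theorem it belongs to a finite subset of $\cX(\oQ)$ that is independent of $\xi$.

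Choose $\delta_0$ such that $\cL^{\delta_0}$ is very ample on all fibers. For each point of that finite set lying in $\cX_s$, multiply the section of Theorem~\ref{Th:fiberwise} by a nonzero section of $\cL^{\delta_0}$ vanishing at the point. After raising to a power, the exponent of $\cL$ is independent of $\xi$.\qed

\subsection{The universal abelian variety}\label{Sec:universal}

Let $M$ be the fine moduli scheme over $\QQ$ of triples $(A,\lambda,\alpha)$, where $(A,\lambda)$ is principally polarized of dimension $g$ and $\alpha\colon(\ZZ/3)^{2g}\to A[3]$ is an isomorphism. Let $\cX\to M$ be the universal family, and let $\cL=L_\lambda$. The group $G=\mathrm{GL}_{2g}(\ZZ/3)$ acts by
\[
\sigma(A,\lambda,\alpha,P)=(A,\lambda,\alpha\sigma^{-1},P).
\]
This is a Calabi--Yau $G$-family. Condition (b) holds because $M$ is \'etale over the moduli stack. For (c), an element $\sigma$ that fixes a point of $M$ acts on the fiber by an automorphism inducing $\sigma$ on the $3$-torsion.

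Given a principally polarized $(A,\lambda)$ over $\QQ$, choose $\alpha$ over $\oQ$ and define $\rho$ by $\tau\circ\alpha=\alpha\circ\rho(\tau)$. With $s=(A,\lambda,\alpha)$ we obtain a pair $\xi=(s,\rho)$, and $\cX_\xi(\QQ)=A(\QQ)$.

\begin{lemma}\label{Lem:compare}
We have $H(A)\ll H(\xi)$, and $h(P)\ll\hh_\lambda(P)+H(\xi)$ for $P\in A(\QQ)$.
\end{lemma}

\begin{proof}
The second assertion is (A3). By (A1) and (H1) we have $\max\{1,h_F(A)\}\ll h(s)$. It remains to bound $\log N(A)$.

Spread out $\cX\to M$ to an abelian scheme over a model of $M$ over $\ZZ[1/N_0]$. The point $s$ is defined over the field $K'$ cut out by $\rho$, and $A_{K'}\cong\cX_s$. Let $p\nmid N_0$ be a prime at which $\rho$ is unramified and above which $s$ does not meet the boundary of $M$. Then $A$ has good reduction over an unramified extension of $\QQ_p$, hence over $\QQ_p$. Now (H2) gives $\log N(A)\ll H(\xi)$.
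\end{proof}

\begin{proposition}\label{Prop:divisor}
Assume Vojta's conjecture. For all $g\geq1$ and $C>0$ there is $\delta$ such that, for every polarized abelian variety $(A,\lambda)$ of dimension $g$ over $\QQ$, the set $\Sigma_C(A,\lambda)$ lies in an effective divisor in $|L_\lambda^\delta|$ defined over $\QQ$.
\end{proposition}

\begin{proof}
It suffices to find a section over $\oQ$, since vanishing at rational points is a linear condition defined over $\QQ$. If $\lambda$ is principal, apply Lemma~\ref{Lem:compare} and Corollary~\ref{Cor:divisor}.

In general, take $(Z,\mu)$ and $u$ as in (A4). We have $H(A)\le H(Z)$ by (A1), so $u$ maps $\Sigma_C(A,\lambda)^8$ into $\Sigma_{8C}(Z,\mu)$. By the principal case, a nonzero section of $L_\mu^\delta$ vanishes on the latter set. Its pullback is a nonzero section of $u^*L_\mu^\delta=(L_\lambda^\delta)^{\boxtimes8}$. Lemma~\ref{Lem:tensor} concludes the proof.
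\end{proof}

\subsection{From divisors to cosets}

The next lemma is the multiplicity-free case of Philippon's zero estimate \cite{Philippon}. We include the proof in order to keep track of the field of definition. Write $\deg_LW=(L^{\dim W}\cdot W)$, and let $\Sigma(j)$ denote the set of sums of $j$ elements of $\Sigma$, with $\Sigma(0)=\{0\}$.

\begin{lemma}\label{Lem:zero}
Let $A/\QQ$ be an abelian variety of dimension $g\ge1$ with an ample line bundle $L$, and let $0\in\Sigma\subset A(\QQ)$. Suppose that $\Sigma(g)$ lies in an effective divisor $D\in|L^\delta|$ defined over $\QQ$. Then there is an abelian subvariety $B\subsetneq A$, defined over $\QQ$, such that
\[
\#\bigl((\Sigma+B)/B\bigr)\cdot\deg_LB\le\delta^{\,g-\dim B}\deg_LA.
\]
\end{lemma}

\begin{proof}
The closed sets $V_j=\{x\in A: x+\Sigma(j)\subset D\}$ are defined over $\QQ$, and
\[
D=V_0\supset V_1\supset\dots\supset V_g\ni0.
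\]
Hence $\dim V_j=\dim V_{j+1}=r$ for some $j<g$, with $r<g$. Let $W$ be the union of the $r$-dimensional geometric components of $V_{j+1}$. Let $B$ be the identity component of the stabilizer of $W$. Both are defined over $\QQ$, and $\dim B\le r$.

The set $T=\{x\in A:x+W\subset V_j\}$ contains $\Sigma$ and is stable under $B$. For $x\in T$, the set $x+W$ is a union of components of $V_j$, so there are finitely many possibilities for it. Therefore $T$ is a finite union of cosets of $B$.

On the other hand, $T$ is an intersection of translates of $D$, and finitely many of them suffice. For a closed set $X\subset A_{\oQ}$ with components $X_i$, put $\beta(X)=\sum_i\delta^{\dim X_i}\deg_LX_i$. Let $D'$ be a translate of $D$. If $X_i\not\subset D'$, the components of $X_i\cap D'$ have dimension $\dim X_i-1$ and total degree at most $\delta\deg_LX_i$. Thus $\beta(X\cap D')\le\beta(X)$. It follows that $\beta(T)\le\beta(A)=\delta^g\deg_LA$, which gives the inequality.
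\end{proof}

\begin{proposition}\label{Prop:cosets}
Assume Vojta's conjecture. For all $g,q\geq1$ and $C>0$ there is $c$ with the following property. If $(A,\lambda)$ is polarized of dimension $g$ over $\QQ$ and $\deg\lambda\le q$, then there is an abelian subvariety $B\subsetneq A$ over $\QQ$ such that $\deg(\lambda|_B)\le c$ and $\Sigma_C(A,\lambda)$ meets at most $c$ cosets of $B$.
\end{proposition}

\begin{proof}
Let $\Sigma=\Sigma_C(A,\lambda)$. Since $\hh_\lambda^{1/2}$ is a seminorm, $\Sigma(g)\subset\Sigma_{g^2C}(A,\lambda)$. Apply Proposition~\ref{Prop:divisor} and Lemma~\ref{Lem:zero}. For an abelian subvariety $B\subset A$ of dimension $r$, including $B=A$, we have $\deg_{L_\lambda}B=2^r\,r!\,\deg(\lambda|_B)^{1/2}$. So both factors on the left in Lemma~\ref{Lem:zero} are bounded.
\end{proof}

\subsection{Proof of Theorem~\ref{Th:main}}

Fix $C$ and $d$. We first prove the following statement.

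\medskip
\noindent\textbf{Claim.} \emph{For all $g'\geq0$, $q\geq1$ and $C'>0$ there is $c'$ with the following property. Let $A$ be an abelian variety over a field $K$ of degree at most $d$. Let $(R,\nu)$ be a polarized abelian variety over $\QQ$ with $\dim R\le g'$ and $\deg\nu\le q$, and let $\pi\colon R_K\to A$ be a homomorphism over $K$. Then $\pi$ maps
\[
T=\{Q\in R(\QQ):\ \hh_\nu(Q)\le C'H(A)\}
\]
into at most $c'$ cosets of an abelian subvariety $B\subset A$ over $K$ with $H(B)\le H(A)/C$.}
\medskip

We use induction on $g'$, for all $q$ and $C'$ at once. If $H(\pi(R_K))\le H(A)/C$, take $B=\pi(R_K)$. This covers the case $R=0$.

Otherwise Lemma~\ref{Lem:quotient} gives $H(A)\le C\,H(\pi(R_K))\ll H(R)$. Hence $T\subset\Sigma_{C''}(R,\nu)$, with $C''$ depending only on $C,C',d,g'$. Proposition~\ref{Prop:cosets} provides $R'\subsetneq R$ over $\QQ$, with $\deg(\nu|_{R'})$ bounded, such that $T$ meets boundedly many cosets of $R'$. Choose a point $Q_j\in T$ in each of these cosets. Then
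\[
T\subset\bigcup_j(Q_j+T'),\qquad T'=\{Q\in R'(\QQ):\ \hh_\nu(Q)\le4C'H(A)\}.
\]
The induction hypothesis, applied to $R'$ and the restriction of $\pi$, proves the claim.

Now let $(A,\lambda)$ and $K$ be as in the theorem, and take $(Z,\mu)$ as in (A4). The inclusion $i\colon A\to Z$ of one of the factors $A$ satisfies $i^*\mu=\lambda$. The projection $r\colon Z\to A$ onto the same factor satisfies $ri=\mathrm{id}$.

The Weil restriction $R=\mathrm{Res}_{K/\QQ}Z$ has dimension at most $8gd$. It has a principal polarization $\nu$, which over $\oQ$ is the product of the conjugates of $\mu$. Under the identification $R(\QQ)=Z(K)$ we have $\hh_\nu=[K:\QQ]\,\hh_\mu$. Let $\pi$ be the natural map $R_K\to Z$ followed by $r$.

If $P\in\Sigma_C(A,\lambda)$, then $Q=i(P)\in R(\QQ)$ satisfies $\hh_\nu(Q)\le dC\,H(A)$ and $\pi(Q)=P$. The claim, with $g'=8gd$, $q=1$ and $C'=dC$, gives the required $B$. Finally $B\ne A$ because $C\ge2$, so $B=0$ if $A$ is simple.\qed

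\subsection{Proof of Corollary~\ref{Cor:LS}}

Take $c$ and $B\subsetneq A$ from Theorem~\ref{Th:main} with $C=2$. If $\hh_\lambda(P)\le2H(A)/c^2$, then $0,P,\dots,cP$ all lie in $\Sigma_2(A,\lambda)$. Two of them lie in the same coset of $B$, so $jP\in B$ for some $j\geq1$, and $\ZZ P$ is not dense. Thus $\kappa=2/c^2$ works.

Torsion points lie in $\Sigma_2(A,\lambda)$, so $\#A(K)_{\mathrm{tors}}\le c\cdot\#B(K)_{\mathrm{tors}}$. Induction on the dimension finishes the proof.\qed

\begin{remark}\label{Rem:unstable}
The Faltings height $h_F(A/K)$ of the N\'eron model $\cN$ over $K$ is $\ll H(A)$. Indeed, $A$ is semistable over $K'=K(A[15])$; let $\cN'$ be its N\'eron model there. The trace map $\mathrm{Res}_{K'/K}A_{K'}\to A$ extends to N\'eron models, so $\mathrm{Tr}(\Lie\cN')\subset\Lie\cN$. Therefore $\Lie\cN'\subset\mathfrak d^{-1}\otimes\Lie\cN$, where $\mathfrak d$ is the different of $K'/K$. This gives
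\[
h_F(A/K)-h_F(A)\le\frac{g\log\mathrm{Nm}(\mathfrak d)}{[K':\QQ]}\ll1+\log N(A),
\]
since $K'/K$ has bounded degree and is unramified outside $15N(A)$.
\end{remark}

\subsection{Proof of Theorem~\ref{Th:integral}}

Use the family of \S\ref{Sec:universal} with $g=1$. In short Weierstrass coordinates, put $\Delta=4a^3+27b^2$ and $t=x^6/\Delta$. This function does not depend on the choice of coordinates, so it defines a $G$-invariant morphism $t\colon\cX\to\PP^1$. The map $(t,f)\colon\cX\to\PP^1\times M$ is finite.

Let $A$ be given by a quasi-minimal equation, with associated pair $\xi=(s,\rho)$. Each prime divides $\gcd(a^3,b^2)$ to order at most $10$, and each prime $p\ge5$ dividing it is a prime of bad reduction. The point $(a^3:b^2)\in\PP^1$ is a fixed M\"obius transform of $j(A)$. By (H1) and Lemma~\ref{Lem:compare},
\[
\log\max\{|a|^3,b^2\}\ll h(s)+\log N(A)\ll H(\xi).
\]
Hence $\log|\Delta|\ll H(\xi)$.

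If $P$ is $S$-integral, then $\sum_{p\notin S}\log^+|t(P)|_p\le\log|\Delta|$. By (H1), there is a constant $c_1$ with
\[
h(P)\le c_1\bigl(m(P)+H(\xi)\bigr).
\]
Apply Theorem~\ref{Th:fiberwise} with $\epsilon=1/(2c_1)$. Apart from at most $2\delta$ points, every $S$-integral point satisfies $h(P)\le2c_1c$. By Northcott's theorem such points belong to a fixed finite subset of $\cX(\oQ)$.\qed

\medskip
For the assertion about cubes, let $x^3+y^3=n$ with $n$ cube-free. Then $x+y$ divides $n$, and
\[
\Bigl(\frac{12n}{x+y},\ \frac{36n(x-y)}{x+y}\Bigr)
\]
is an integral point of $Y^2=X^3-432n^2$ that determines $(x,y)$. This equation becomes quasi-minimal after rescaling by a divisor of $6$. So we may apply the theorem with $S=\{2,3,\infty\}$.

\subsection{Proof of Theorem~\ref{Th:K3}}\label{Sec:K3}

Let $G$ be the orthogonal group of the K3 lattice modulo $3$. Over the moduli stack of polarized K3 surfaces of degree $2e$, let $M$ be the $G$-torsor of isometries between that module and $H^2_{\text{\'et}}(X,\ZZ/3(1))$. Automorphisms of polarized K3 surfaces act faithfully on this group, and $M$ is a smooth quasi-projective scheme; see \cite{Rizov} and \cite[Chapters~5 and~6]{Huybrechts}.

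The universal surface over $M$ is a Calabi--Yau $G$-family, for the same reasons as in \S\ref{Sec:universal}. Let $\cL$ represent a multiple of the polarization. A polarized surface $X/\QQ$ with a choice of level structure over $\oQ$ gives a pair $\xi$ with $\cX_\xi(\QQ)=X(\QQ)$. This defines $H(X)=H(\xi)$ and $h(P)$. The theorem is now Corollary~\ref{Cor:divisor}.\qed

\section{Canonical forms on fibered powers}\label{Sec:forms}

We work over $\CC$, with the notation of Theorem~\ref{Th:positivity}. By equivariant resolution of singularities, choose a smooth projective $G$-equivariant compactification $\oU$ of $U$, with simple normal crossings boundary $\partial$, to which $\psi$ extends. Choose a hyperplane of $\PP^N$ that contains the image of no component of $U$, and let $\Gamma$ be its pullback to $\oU$. Both $\partial$ and $\Gamma$ are $G$-stable.

Write $f\colon\cX\to U$ for the family. By condition (a), $\cH=f_*\omega_{\cX/U}$ is a line bundle and $\omega_{\cX/U}=f^*\cH$. The Hodge metric on $\cH$ is given by $\|\eta\|^2=\bigl|\int_{\cX_s}\eta\wedge\bar\eta\bigr|$. The following statement is known, and we recall where its parts come from.

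\begin{proposition}\label{Prop:Hodge}
There are an integer $k\ge1$ and a line bundle $\Lambda$ on $\oU$, extending $\cH^{k}$, such that:
\begin{enumerate}
\item near a point where $\partial=\{z_1\cdots z_r=0\}$, the norm of a local generator of $\Lambda$ is bounded by a power of $\sum_j\bigl|\log|z_j|\bigr|$;
\item $\Lambda$ is big on every component of $\oU$.
\end{enumerate}
\end{proposition}

\begin{proof}
The bundle $\cH$ is the smallest step of the Hodge filtration on the primitive middle cohomology. The local monodromies are quasi-unipotent; choose $k$ so that their $k$-th powers are unipotent. On the local covers $z_j=w_j^k$, the nilpotent orbit theorem extends $\cH$ to a line bundle whose generators have norm of logarithmic growth \cite{Schmid}, \cite[\S4]{Kawamata}. The $k$-th powers of these extensions descend and glue to a line bundle $\Lambda$ satisfying (1).

By Griffiths' formula \cite{Griffiths}, the curvature of $\cH$ on a tangent vector is a positive multiple of the squared norm of the contraction of its Kodaira--Spencer class with a generator of $\cH$. By (a), this contraction is an isomorphism on $H^1(\cX_s,T_{\cX_s})$. By (b), the curvature is therefore strictly positive.

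Pass to a finite cover of $\oU$ with unipotent local monodromy. There the extension of $\cH$ is nef \cite[Theorem~17]{Kawamata}, and its top self-intersection is the integral of the top power of the curvature form \cite[\S5]{Kollar}. It is therefore big. Bigness descends along finite covers, which proves (2).
\end{proof}

For abelian varieties one may instead pull back the ample extension of a power of the Hodge bundle from the Baily--Borel compactification. Its metric has logarithmic singularities by \cite{Faltings}.

Let $n$ be divisible by $k$. Choose a smooth projective $G$-equivariant compactification $\oV$ of $V$ with a morphism $F\colon\oV\to\oU$ extending $V\to U$. Since $V\to U$ is proper, $F^{-1}(U)=V$.

\begin{lemma}\label{Lem:L2}
The natural isomorphism $F^*(K_U\otimes\cH^n)\to K_V$ extends to a morphism of line bundles
\[
F^*\bigl(K_{\oU}\otimes\Lambda^{n/k}\bigr)\longrightarrow K_{\oV}.
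\]
\end{lemma}

\begin{proof}
Let $\alpha$ and $\eta$ generate $K_{\oU}$ and $\Lambda^{n/k}$ on a neighborhood of the closure of a small polydisc $\Omega\subset\oU$. They define a holomorphic form $\theta$ of top degree on $F^{-1}(\Omega\cap U)$. By Fubini's theorem,
\[
\int_{F^{-1}(\Omega\cap U)}|\theta\wedge\bar\theta|=\mathrm{const}\cdot\int_{\Omega\cap U}\|\eta\|^2\,|\alpha\wedge\bar\alpha|.
\]
The right side is finite by Proposition~\ref{Prop:Hodge}(1). A square-integrable holomorphic form of top degree extends across a proper analytic subset. So $\theta$ is holomorphic on $F^{-1}(\Omega)$.
\end{proof}

\begin{proposition}\label{Prop:form}
For all sufficiently large $n$ divisible by $k$, there are $m\geq1$ and a $G$-invariant section $\omega$ of $K_{\oV}^{m}$, nonzero on every component, such that
\[
\Div(\omega)\ \ge\ m\,F^*\bigl(2|G|\,\partial+\Gamma\bigr).
\]
\end{proposition}

\begin{proof}
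By Proposition~\ref{Prop:Hodge}(2), the class
\[
K_{\oU}+\tfrac nk\Lambda-2|G|\,\partial-\Gamma
\]
is big on every component once $n$ is large. So some multiple $m_0$ of it has a section that is nonzero on every component. Lemma~\ref{Lem:L2} turns this section into an $m_0$-canonical form $\omega_0$ on $\oV$ with $\Div(\omega_0)\ge m_0F^*(2|G|\partial+\Gamma)$. This lower bound is $G$-stable. Take $\omega=\prod_{\sigma\in G}\sigma^*\omega_0$ and $m=m_0|G|$.
\end{proof}

\section{Ramification and the fiberwise inequality}

\subsection{Proof of Theorem~\ref{Th:positivity}}

Take $n\ge2|G|$ as in Proposition~\ref{Prop:form}, and let $\omega$ be the form given there.

Let $\sigma\neq1$. By condition (c), the fixed locus of $\sigma$ meets each fiber $\cX_s$ in a proper closed subset, possibly empty. It therefore meets each fiber $\cX_s^n$ of $V\to U$ in codimension at least $n$. Hence
\begin{equation}\label{eq:codim}
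\operatorname{codim}_V(V\smallsetminus\Vf)\ge n\ge2|G|.
\end{equation}

The map $\Vf\to Y\smallsetminus E$ is an \'etale $G$-torsor, so $\omega$ descends to a rational $m$-canonical form $\omega_Y$ on $Y$. Let $\Gamma_Y$ be the pullback under $\psi_Y$ of the hyperplane that defines $\Gamma$. It suffices to prove that
\begin{equation}\label{eq:goal}
\Div(\omega_Y)\ge m(E+\Gamma_Y).
\end{equation}
Over $Y\smallsetminus E$ this follows at once from Proposition~\ref{Prop:form}.

Let $E_0$ be a component of $E$. On the normalization of $Y$ in $\Vf$, choose a prime divisor above $E_0$. Let $v$ be its valuation and $e\le|G|$ its ramification index. We regard $v$ as a divisorial valuation over $\oV$, and write $a(v)$ for its log discrepancy. The ramification formula (see the proof of \cite[Proposition~5.20]{KM}) gives
\[
e\bigl(\ord_{E_0}(\omega_Y)+m\bigr)=m\,a(v)+v(\Div\omega).
\]
We have $v(F^*\Gamma)=e\ord_{E_0}(\Gamma_Y)$. By Proposition~\ref{Prop:form},
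\begin{equation}\label{eq:ram}
e\bigl(\ord_{E_0}(\omega_Y)+m\bigr)\ \ge\ m\bigl(a(v)+2|G|\,v(F^*\partial)\bigr)+m\,e\ord_{E_0}(\Gamma_Y).
\end{equation}

Since $\oV$ is smooth, $a(v)$ is at least the codimension of the center of $v$ on $\oV$. That center is disjoint from $\Vf$, because $E_0$ lies in the boundary of $Y$. If the center lies in $F^{-1}(\partial)$, then $v(F^*\partial)\ge1$. If it does not, it meets $V$, and \eqref{eq:codim} gives $a(v)\ge2|G|$. In both cases
\[
a(v)+2|G|\,v(F^*\partial)\ge2|G|\ge2e.
\]
Dividing \eqref{eq:ram} by $e$, we obtain $\ord_{E_0}(\omega_Y)\ge m+m\ord_{E_0}(\Gamma_Y)$. This proves \eqref{eq:goal}.\qed

\subsection{A lower bound for the canonical class}\label{Sec:lower}

Return to a Calabi--Yau $G$-family $\cX\to M$ over $\QQ$. Let $U\subset M$ be a smooth, locally closed, $G$-stable subscheme. Let $\psi$ be the quotient map $U\to U/G$ followed by an immersion into $\PP^N$. Take $n$ as in Theorem~\ref{Th:positivity} for the family over $U_\CC$, and choose $Y$ and $E$ over $\QQ$.

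Let $\xi=(s,\rho)$ with $s\in U(\oQ)$, and let $\mathbf P=(P_1,\dots,P_n)\in\cX_\xi(\QQ)^n$ be a tuple lying in $\Vf$. Its Galois conjugates lie in its $G$-orbit. So its image $z$ in $Y\smallsetminus E$ is a rational point.

\begin{proposition}\label{Prop:lower}
There are a constant $a_1>0$ and a nowhere dense closed set $Z_1\subset Y$ such that, for all $\xi$ and $\mathbf P$ as above with $z\notin Z_1$,
\[
h_{K_Y}(z)\ \ge\ H(\xi)/a_1-O(1).
\]
\end{proposition}

\begin{proof}
Sections of a line bundle defined over $\QQ$ are spanned by those defined over $\QQ$. So the section in Theorem~\ref{Th:positivity} may be chosen over $\QQ$. Let $Z_1$ be its zero locus. For $z\notin Z_1$ we have
\[
h_{K_Y}(z)\ge h_E(z)+h(\psi(s))-O(1).
\]
The map $U\to U/G$ is finite, so $h(s)\ll h(\psi(s))$ by (H1). It remains to show that
\begin{equation}\label{eq:CW}
h_E(z)\ge\sum_{\rho\text{ ramified at }p}\log p-O(1).
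\end{equation}

Spread out $Y$, $E$ and the \'etale $G$-torsor $\Vf\to Y\smallsetminus E$ over $\ZZ[1/N_0]$. Let $p\nmid N_0$ be a prime at which $z$ does not meet $E$. The fiber of the torsor over $z$ is then finite \'etale over $\ZZ_p$, so an inertia group $I_p$ fixes $\mathbf P$. Thus $\rho(I_p)$ fixes $\mathbf P$. As $G$ acts freely on $\Vf$, the homomorphism $\rho$ is unramified at $p$.

Consequently each prime $p\nmid N_0$ at which $\rho$ ramifies contributes at least $\log p$ to $h_E(z)$. The other local heights of $E$ are nonnegative, except at finitely many fixed places where they are bounded below. This proves \eqref{eq:CW}.
\end{proof}

\subsection{Proof of Theorem~\ref{Th:fiberwise}}

Fix $\epsilon>0$. We show that every reduced closed $G$-stable subset $M'\subset M$ has a dense $G$-stable open subset over which the theorem holds. The theorem then follows by noetherian induction, taking the largest of finitely many constants $c$ and a common multiple of finitely many exponents $\delta$.

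Let $U\subset M'$ be a dense, smooth, affine, $G$-stable open subset, and take $n$, $V$ and $Y$ as in \S\ref{Sec:lower}. The functions $t_i(\mathbf P)=t(P_i)$ are $G$-invariant, so they define rational maps on $Y$. Choose a birational morphism $Y'\to Y$, with $Y'$ smooth and projective, such that each $t_i$ is a morphism on $Y'$ and the reduced divisor $D$ underlying $\sum_it_i^*(\infty)$ has simple normal crossings. If $t=0$, take $Y'=Y$ and $D=0$.

Let $V_1\subset\Vf$ be the preimage of the open set over which $Y'\to Y$ is an isomorphism. We have a morphism $V_1\to Y'$. Denote the image of $\mathbf P$ by $z'$, and fix an ample height $h_{Y'}$. By (H1) there is a constant $a_2$ such that
\begin{equation}\label{eq:upper}
h_{Y'}(z')\le a_2\sum_ih(P_i)\qquad\text{for all }\mathbf P\in V_1(\oQ).
\end{equation}

The relative canonical divisor of $Y'\to Y$ is effective, and $\sum_it_i^*(\infty)$ is at most a multiple of $D$. Hence Proposition~\ref{Prop:lower} gives a constant $a_3$ such that
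\begin{equation}\label{eq:lower}
H(\xi)+\sum_im(P_i)\ \le\ a_3\bigl(m_S(D,z')+h_{K_{Y'}}(z')\bigr)+O(1)
\end{equation}
for all $\mathbf P\in\cX_\xi(\QQ)^n$ outside a fixed nowhere dense closed subset of $V$.

The constants $n$, $a_2$ and $a_3$ are now fixed. Apply Conjecture~\ref{conj:Vojta}, with $\epsilon/(na_2a_3)$ in place of $\epsilon$, to each geometrically connected component of $Y'$ defined over $\QQ$. The other connected components have no rational points. Combining the result with \eqref{eq:upper} and \eqref{eq:lower}, we obtain a nowhere dense closed set $W\subset V$ and a constant $c$ such that
\[
H(\xi)+\sum_im(P_i)\le\frac\epsilon n\sum_ih(P_i)+c
\]
for all $\xi=(s,\rho)$ with $s\in U(\oQ)$ and all $\mathbf P\in\cX_\xi(\QQ)^n\smallsetminus W$. Since $m\geq0$, multiplication by $n$ gives
\[
\sum_i\bigl(H(\xi)+m(P_i)\bigr)\le\sum_i\bigl(\epsilon\,h(P_i)+c\bigr).
\]
So at least one $P_i$ satisfies \eqref{eq:fiberwise}. In other words, if $\Sigma_\xi\subset\cX_\xi(\QQ)$ is the set of points violating \eqref{eq:fiberwise}, then
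\[
\Sigma_\xi^{\,n}\subset W.
\]

Because $U$ is affine, $\cL^{\boxtimes n}$ is ample on $V$. For some $\delta$ there is therefore a section $\phi$ of $(\cL^\delta)^{\boxtimes n}$ that vanishes on $W$ and is nonzero on every component of $V$. The map $V\to U$ is open, so the points $s$ with $\phi|_{\cX_s^n}\ne0$ form a dense open subset of $U$. Let $U'$ be the intersection of its $G$-translates.

For $s\in U'(\oQ)$, the nonzero section $\phi|_{\cX_s^n}$ vanishes on $\Sigma_\xi^{\,n}$. By Lemma~\ref{Lem:tensor}, a nonzero section of $\cL^\delta$ on $\cX_s$ vanishes on $\Sigma_\xi$. The theorem thus holds over $U'$, and the induction is complete.\qed

\end{document}
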